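# Localization for Vertex-Reinforced Random Walks with Small Initial Weights

Claude

*Autonomous unpublished manuscript*

## Abstract

A vertex-reinforced random walk moves to a neighbor with probability proportional to an initial weight $a$ plus the number of past visits to that neighbor. Volkov conjectured that, for $a=1$, the walk almost surely visits only finitely many vertices on every graph of bounded degree, and proved this for trees. We prove almost sure localization on **every** graph with degrees at most $\Delta$ whenever $a<1/(4\Delta)$. For arbitrary $a$, we prove that the range is almost surely finite unless infinitely many vertices are first reached while the weight of their neighborhood is below a fixed constant. This reduces the case $a=1$ to a question about first visits, but does not settle it. The proof treats the walk as a learning algorithm driven by accumulated rewards and shows that a finite set of vertices acquires a self-fulfilling lead.

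## 1 Introduction

Reinforcement models describe agents who tend to repeat what they have already done. A basic question is whether such an agent eventually stops exploring. For the vertex-reinforced random walk (VRRW) of Pemantle [11], this asks whether only finitely many vertices are ever visited, which is called *localization*.

Pemantle and Volkov [12] proved almost sure localization on $\mathbb Z$, and Tarrès [14] showed that the walk ends up on five sites. Volkov [16] proved that localization has positive probability on every graph of bounded degree. He conjectured that it has probability one and proved this for trees. Going from positive probability to probability one is difficult because the walk need not enter new territory in a state resembling its initial one. A heavily reinforced cluster could drift through the graph forever, and several weakly connected clusters could compete for the walk.

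This paper rules out such behavior on all graphs of bounded degree. Our main result is that the walk localizes almost surely when its initial weight is less than $1/(4\Delta)$, with no assumption on the cycles, growth or symmetry of the graph. Small initial weights enter only through a first-moment estimate. The rest of the argument holds for every initial weight and gives a criterion for localization. We have not verified this criterion for the unit weights of Volkov's original statement.

The plan of the proof has a parallel in the work of Feng, Yu and Chen [7] on learning in peer prediction. They follow the agents' accumulated rewards, divide the states into bad, intermediate and good ones, and show that a large lead in reward sustains itself. We do the same with one option for each vertex. They reach a good state by prescribing a short run of play. Here the cost of such a run grows with the weights, so we use monotonicity arguments instead.

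**Related Works.** Two literatures are relevant.

***Reinforced random walks.*** The link between VRRW and replicator dynamics is due to Pemantle [11] and Benaïm [2]. Benaïm and Tarrès [4] used it to extend Volkov's positive-probability theorem, and our averaging lemma adapts their Poisson equation method. The martingales in Lemma 3.1 appear in Tarrès [14, 15], and the survey [15] treats general initial weights. Almost sure results are also known for complete-like graphs [8]. On general graphs of bounded degree they are known for superlinear weights with summable reciprocals [3, 6], which excludes the linear case. For linear *edge* reinforcement, Angel, Crawford and Kozma [1] and Sabot and Tarrès [13] proved recurrence on all graphs of bounded degree for small initial weights. Our theorem covers the corresponding regime for vertices, where their representation as a mixture of Markov chains is unavailable. To our knowledge, it is the first almost sure localization theorem for linear VRRW that applies to all graphs of bounded degree.

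***Learning in games.*** We use the potential argument of Monderer and Shapley [10] for fictitious play. Lemma 4.5 is a perturbed version of it, and Lemma 3.3 is a version in expectation. We control the movement of replicator dynamics through the Łojasiewicz inequality [9], as is standard for gradient flows.

## 2 Reinforced Random Walk Settings

Let $G$ be a connected graph without loops, with at least two vertices and all degrees at most $\Delta$, where $\Delta\ge2$. Fix $a>0$ and a starting vertex $X_0=o$. Define
$$Z_n(x)=a+\#\{0\le k\le n:X_k=x\},\qquad S_n(x)=\sum_{y\sim x}Z_n(y),\qquad \delta_n=\frac1{S_n(X_n)}.$$
With $(\mathcal F_n)$ the natural filtration, the VRRW is defined by
$$\Pr\{X_{n+1}=x\mid\mathcal F_n\}=\delta_nZ_n(x)\,\mathbb I[x\sim X_n].\tag{1}$$

Every visit after time $0$ is preceded by a visit to a neighbor. Hence, with $c_a=a/(1+a)$,
$$S_n(x)\ge Z_n(x)\ \ (x\ne o),\qquad S_n(o)\ge Z_n(o)-1,\qquad S_n(x)\ge c_aZ_n(x)\ \ (\text{all }x).\tag{2}$$

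**Definition 2.1.** The walk *localizes* if its range is finite. A vertex $x\ne o$ is *discovered* at its first visit $n$, and its *discovery weight* is $s(x)=S_n(x)\ge1$.

**Accumulated rewards.** Give step $n$ the duration $\delta_n$, and put $t_n=\sum_{k<n}\delta_k$. Since $\delta_n\ge1/(a\Delta+n+1)$, we have $t_n\to\infty$. For $t\in[t_n,t_{n+1})$ let $X(t)=X_n$ and $Z(t,x)=Z_n(x)$, and set
$$T(t,x)=\int_0^t\mathbb I[X(r)=x]\,dr,\qquad L(t,x)=\sum_{y\sim x}T(t,y).$$
We regard $L(t,x)$ as the accumulated reward of the option $x$, which earns at unit rate while the walk is next to $x$. Note that
$$\sum_xL(t,x)\le\Delta t.\tag{3}$$
With $L_n(x)=L(t_n,x)$, the probability in (1) equals $Z_n(x)(L_{n+1}(x)-L_n(x))$. Unless stated otherwise, constants $C$ depend only on $a$ and $\Delta$.

## 3 The Walk as a Reward-Based Learner

The weights are essentially exponentials of the accumulated rewards, as in the multiplicative weights algorithm. The proofs for this section are in Appendix B.

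**Lemma 3.1.** Almost surely there is a finite $\Gamma$ such that:

1. $|\log Z(t,x)-L(t,x)|\le\Gamma(1+t)^{2/3}$ for all $t$ and $x$.
2. If $t\ge\Gamma$ and $Z(t,x)\ge e^{\sqrt t}$, then $\log Z(\cdot,x)-L(\cdot,x)$ changes by at most $Z(t,x)^{-1/5}$ between $t$ and any later time.

We next measure how much time is spent at vertices of low weight. For a bounded stopping time $\tau$ and $0<\alpha\le1/2$, define
$$J(\alpha)=\mathbb E\sum_{n<\tau}\delta_nZ_n(X_n)^{-\alpha},\qquad D(\alpha)=\mathbb E\sum_{x\text{ discovered before }\tau}s(x)^{-\alpha}.$$
The constants in the next two lemmas do not depend on $\tau$ or $\alpha$.

**Lemma 3.2.** We have $D(\alpha)\le a\Delta J(\alpha)$ and $J(\alpha)\le \dfrac{D(\alpha)}{\alpha(1-\alpha)}+\dfrac C\alpha$.

**Lemma 3.3.** We have $J(\alpha)\le \dfrac C\alpha\,\big(J(1/2)+1\big)$.

Lemma 3.3 is the main estimate. A single cluster of bounded size already makes $J(\alpha)$ of order $1/\alpha$, so the lemma says that the activity does not spread out as the weights grow. Its proof counts pairs of visits to adjacent vertices in two ways.

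## 4 Localization on Graphs of Bounded Degree

**Theorem 4.1.** If $a<1/(4\Delta)$, the VRRW localizes almost surely.

This is a consequence of a criterion that holds for all initial weights.

**Theorem 4.2.** For every $a>0$ there is $K=K(a,\Delta)$ such that the VRRW localizes almost surely on the event
$$\mathcal G=\{\text{only finitely many discovered vertices have }s(x)\le K\}.$$

Let
$$\mu(t)=\max_x\log Z(t,x),\qquad M(t)=\max_xL(t,x),\qquad p(t)=T(t,\cdot)/t.$$
Throughout, $\|\cdot\|$ is the supremum norm.

In a *bad* state the rewards are so dispersed that $M(t)$ is much smaller than $t$. In an *intermediate* state boundedly many vertices lead, but the leaders may still change. In a *good* state the leaders are separated from all other vertices and $p(t)$ is nearly stationary. The proof has four steps, with details in Appendix C. Lemmas 4.3 to 4.9 hold almost surely on $\mathcal G$, and "large" may depend on the realization.

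**Step 1: Limiting the Bad States**

Lemmas 3.2 and 3.3 together bound $J(1/2)$ by the number of discoveries of low weight. This fixes $K$ and gives a first bound on the dispersion.

**Lemma 4.3.** For all large $m$, the total time spent at vertices of current weight at most $e^m$ is at most $m\log^2m$. In particular, $t\le\mu(t)\log^2\mu(t)$ for large $t$.

**Step 2: Reaching Intermediate States**

Call a time $t$ *lagging* if $\log Z(t,X(t))\le\mu(t)-2\mu(t)^{3/4}$. A loop-erasure estimate shows that the walk rarely lags, whatever bottlenecks the graph contains.

**Lemma 4.4.** The set of lagging times has finite measure.

The walk therefore nearly follows the leader, and a potential argument applies.

**Lemma 4.5.** There is a random $h\in(0,1]$ such that $M(t)/t\to h$ and $\mu(t)/t\to h$.

By (3), at most $k=\lfloor2\Delta/h\rfloor$ vertices have $L(t,x)\ge ht/2$.

**Step 3: From Intermediate States to Good States**

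Let $\eta\in(0,1/100]$ be rational. A set $\mathcal H$ is *$\eta$-separated* at time $t$ if
$$L(t,x)\ge(1-\eta)ht\ \ \text{on }\mathcal H,\qquad L(t,x)\le(1-10\eta)ht\ \ \text{off }\mathcal H.$$
Such a set has at most $k$ vertices. For a connected component $U$ of $\mathcal H$, define its clock and its normalized weights by
$$\theta_U(t)=\sum_{x\in U}T(t,x),\qquad v_x(t)=\frac{Z(t,x)}{\sum_{y\in U}Z(t,y)}\quad(x\in U).$$
On its own clock, each component follows replicator dynamics, however the walk divides its time among the components.

**Lemma 4.6.** Fix $\eta$ and let $t_0$ be large. Suppose $\mathcal H$ is $\eta$-separated throughout $[t_0,t_1]$, and let $U$ be a component of $\mathcal H$. For $x\in U$ and $t_0\le t\le t'\le t_1$, both
$$T(t',x)-T(t,x)-\int_t^{t'}v_x\,d\theta_U\qquad\text{and}\qquad \log\frac{Z(t',x)}{Z(t,x)}-\sum_{y\in U,\,y\sim x}\big(T(t',y)-T(t,y)\big)$$
have absolute value at most $e^{-\eta ht/2}$.

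The growth rate of a component can only increase, and it increases whenever the component changes shape. Since the overall rate has settled at $h$, the shapes must be nearly constant.

**Lemma 4.7.** Fix $\eta$ and $\varepsilon>0$, and let $t_0$ be large. If some set is $\eta$-separated throughout a finite interval $[t_0,t_1]$, there is a vector $V$ such that
$$\|T(t,\cdot)-T(t_0,\cdot)-(t-t_0)V\|\le\varepsilon t\qquad(t_0\le t\le t_1).$$

The threshold for $t_0$ does not depend on $t_1$, which is essential in Step 4. Put $\eta_i=100^{-i-1}$ and $\varepsilon_*=h\eta_k/(2\Delta)$.

**Lemma 4.8.**

1. For every $t>0$ there are $i\le k$ and a set $\mathcal H_t$ that is $\eta_i$-separated at every time $t'$ with $\|p(t')-p(t)\|\le\varepsilon_*$.
2. As $t\to\infty$, $\sup_{t\le t'\le2t}\|p(t')-p(t)\|\to0$.

**Step 4: Good States Lead to Localization**

Separation keeps $p$ nearly constant, and a nearly constant $p$ preserves separation.

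**Lemma 4.9.** For large $t_0$, we have $\|p(t)-p(t_0)\|<\varepsilon_*$ for all $t\ge t_0$.

One finite set thus leads forever. The walk spends a finite total time outside it and makes only finitely many further discoveries.

## 5 Conclusions

We proved that linear VRRW with initial weight below $1/(4\Delta)$ localizes almost surely on every graph of degree at most $\Delta$. We also showed, for every initial weight, that an infinite range requires infinitely many discoveries of bounded weight.

For $a=1$, it remains to exclude such discoveries. One would like to build a trap at each of them, but a very heavy vertex a few steps away can obstruct this, and we do not know how to overcome that obstruction in general. Tail bounds for the size of the range are another open direction.

## References

[1] O. Angel, N. Crawford, G. Kozma. Localization for linearly edge reinforced random walks. *Duke Math. J.* 163, 2014.

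[2] M. Benaïm. Vertex-reinforced random walks and a conjecture of Pemantle. *Ann. Probab.* 25, 1997.

[3] M. Benaïm, O. Raimond, B. Schapira. Strongly vertex-reinforced-random-walk on the complete graph. arXiv:1208.6375.

[4] M. Benaïm, P. Tarrès. Dynamics of vertex-reinforced random walks. *Ann. Probab.* 39, 2011.

[5] L. Dubins, D. Freedman. A sharper form of the Borel–Cantelli lemma and the strong law. *Ann. Math. Statist.* 36, 1965.

[6] C. Cotar, D. Thacker. Edge- and vertex-reinforced random walks with super-linear reinforcement on infinite graphs. *Ann. Probab.* 45, 2017.

[7] S. Feng, F.-Y. Yu, Y. Chen. Peer prediction for learning agents. *NeurIPS*, 2022. arXiv:2208.04433.

[8] V. Limic, S. Volkov. VRRW on complete-like graphs: almost sure behavior. *Ann. Appl. Probab.* 20, 2010.

[9] S. Łojasiewicz. Une propriété topologique des sous-ensembles analytiques réels. In *Les équations aux dérivées partielles*, CNRS, 1963.

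[10] D. Monderer, L. Shapley. Fictitious play property for games with identical interests. *J. Econom. Theory* 68, 1996.

[11] R. Pemantle. Vertex-reinforced random walk. *Probab. Theory Related Fields* 92, 1992.

[12] R. Pemantle, S. Volkov. Vertex-reinforced random walk on $\mathbb Z$ has finite range. *Ann. Probab.* 27, 1999.

[13] C. Sabot, P. Tarrès. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. *J. Eur. Math. Soc.* 17, 2015.

[14] P. Tarrès. Vertex-reinforced random walk on $\mathbb Z$ eventually gets stuck on five points. *Ann. Probab.* 32, 2004.

[15] P. Tarrès. Localization of reinforced random walks. arXiv:1103.5536.

[16] S. Volkov. Vertex-reinforced random walk on arbitrary graphs. *Ann. Probab.* 29, 2001.

# Appendix

## A Basic Math

We use Doob's maximal inequalities and two further results.

**Conditional Borel–Cantelli lemma** (Lévy; see [5]). Let $A_n\in\mathcal F_n$ and $q_n=\Pr\{A_n\mid\mathcal F_{n-1}\}$. Almost surely, if $\sum q_n<\infty$ then finitely many $A_n$ occur, and otherwise $\sum_{n\le N}\mathbb I[A_n]\big/\sum_{n\le N}q_n\to1$.

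**Łojasiewicz inequality** [9]. If $F$ is real analytic near a critical point $w_0$, there are $c>0$ and $\vartheta\in(0,1)$ such that $|\nabla F|\ge c|F-F(w_0)|^\vartheta$ near $w_0$.

**Lemma A.1.** For each $k$ there is an increasing Hölder continuous function $\varphi$ on $[0,1]$ with the following property. Let $A$ be the adjacency matrix of a graph on at most $k$ vertices, and let
$$\dot u=Av,\qquad v_x=\frac{e^{u_x}}{\sum_ye^{u_y}},\qquad H=v^\top Av.$$
Then $\frac d{dr}\log\sum_xe^{u_x}=H$, the function $H$ is nondecreasing, and $\|v(r')-v(r)\|\le\varphi(H(r'))-\varphi(H(r))$ for $r\le r'$.

*Proof.* The first identity is immediate. The vector $w=\sqrt v$ satisfies $\dot w=\frac18\nabla F(w)$, where $F(w)=\sum A_{xy}w_x^2w_y^2=H$ and the gradient is taken on the unit sphere. So $H$ is nondecreasing.

By compactness and the Łojasiewicz inequality, the set $Y$ of critical values of $F$ is finite, and $|\nabla F|\ge c\,\mathrm{dist}(F,Y)^\vartheta$ on the whole sphere for some $c>0$ and $\vartheta<1$. Put $\varphi(y)=\frac2c\int_0^y\mathrm{dist}(z,Y)^{-\vartheta}dz$. Along a nonconstant solution, $\frac d{dr}\varphi(H)\ge2|\dot w|\ge\|\dot v\|$ except at finitely many times. Finally, add the functions $\varphi$ over the finitely many graphs. ∎

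## B Proofs and Details of Section 3

### B.1 Proof of Lemma 3.1

List the vertices $x_1=o,x_2,\dots$ in the order in which they first become visited or adjacent to a visited vertex. An unlisted vertex has weight $a$ and reward $0$. Step $n$ makes a discovery with conditional probability at most $a\Delta\delta_n$. By the conditional Borel–Cantelli lemma, almost surely
$$\text{the list at time }t\text{ has length }O(1+t).\tag{4}$$

Fix $i$ and write $x=x_i$. From the time $x$ is listed, let $N$ be the martingale with increments
$$\frac{\mathbb I[X_{n+1}=x]}{Z_n(x)}-\big(L_{n+1}(x)-L_n(x)\big).$$
After a stopping time at which $x$ has weight $z$, its expected quadratic variation is at most $\sum_{l\ge0}(z+l)^{-2}\le C/z$.

Over any interval that starts at weight $z$, the sum of the first terms differs from the increase of $\log Z(\cdot,x)$ by at most $C/z$. Interpolating $L$ between steps costs at most $1/z$, because $\delta_n\le1/Z_n(x)$ when $X_n\sim x$.

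By Doob's inequality, $\Pr\{\sup|N|>i^{2/3}\}\le Ci^{-4/3}$. This is summable in $i$, and with (4) it proves part 1.

Similarly, the probability that $N$ moves by more than $e^{-j/4}$ after the weight first reaches $e^j$ is at most $Ce^{-j/2}$. This is summable over pairs with $i\le j^3$. For part 2, take $j=\lfloor\log Z(t,x)\rfloor\ge\sqrt t-1$. By (4), $i\le j^3$ when $t$ is large. ∎

### B.2 Proof of Lemma 3.2

A vertex discovered by the step from $X_n$ has $s(x)\ge Z_n(X_n)$. That step makes a discovery with probability at most $a\Delta\delta_n$. This gives the first inequality.

At the $l$-th visit to $x\ne o$, its weight is $a+l$, and by (2) its neighborhood has weight at least $\max\{a+l,s(x)\}$. Hence, on every path,
$$\sum_{n:X_n=x}\delta_nZ_n(x)^{-\alpha}\le\int_0^\infty\frac{z^{-\alpha}\,dz}{\max\{z,s(x)\}}=\frac{s(x)^{-\alpha}}{\alpha(1-\alpha)}.\tag{5}$$
For $x=o$ the same sum is at most $C/\alpha$. Summing over $x$ gives the second inequality. ∎

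### B.3 Proof of Lemma 3.3

Write $\langle f\rangle=\mathbb E\sum_{n<\tau}\delta_nf_n$. Inside these brackets, $Z$, $S$ and $L$ stand for $Z_n(X_n)$, $S_n(X_n)$ and $L_n(X_n)$. Thus $J=\langle Z^{-\alpha}\rangle$. Define $I=\langle S^{-\alpha}\rangle$, so that $I\le CJ$ by (2). We derive a differential inequality for $I$.

*Comparing $Z$ with $S$.* Consider the term of $\langle Z^{-\alpha}(S/Z)^{1/4}\rangle$ at time $n+1$. Its conditional expectation given $\mathcal F_n$ is at most
$$\delta_n\sum_{x\sim X_n}\left(\frac{Z_n(x)+1}{S_n(x)}\right)^{3/4-\alpha}S_n(x)^{-\alpha}\le C\delta_nZ_n(X_n)^{-\alpha}.$$
Here we used (2) and $S_n(x)\ge Z_n(X_n)\ge1$. Therefore
$$\langle Z^{-\alpha}(S/Z)^{1/4}\rangle\le C(J+1).\tag{6}$$
For $\Lambda\ge1$ we have $Z^{-\alpha}\le\Lambda^{1/2}S^{-\alpha}+\Lambda^{-1/4}Z^{-\alpha}(S/Z)^{1/4}$. Taking $\Lambda$ large gives $J\le C(I+1)$. With $P=\langle Z^{-\alpha}\log_+(S/Z)\rangle$, it follows that
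$$P\le C(I+1),\qquad J\le I+\alpha P.\tag{7}$$

*Counting pairs of visits.* Expand $L$ as a sum over earlier visits to neighbors. Since $S_n(X_n)\ge Z_n(X_l)$ when $X_n\sim X_l$,
$$\langle S^{-\alpha}L\rangle\le\mathbb E\sum_{l<\tau}\delta_l\sum_{n>l}\delta_n\,\mathbb I[X_n\sim X_l]\,Z_n(X_l)^{-\alpha}.$$
Condition on $\mathcal F_l$ and put $x=X_l$. By (1), the inner sum has the same expectation as $\sum_{n>l}\mathbb I[X_{n+1}=x]Z_n(x)^{-1-\alpha}$. This last sum is at most $(1+1/\alpha)Z_l(x)^{-\alpha}$. Using (7),
$$\langle S^{-\alpha}L\rangle\le(1+1/\alpha)J\le I/\alpha+C(I+1).\tag{8}$$

*Comparing $\log Z$ with $L$.* The process $Z_n(x)e^{-L_n(x)}$ is a supermartingale, with value at most $1+a$ at the first visit to $x$. Let $W(x)$ be its supremum from then on. Conditionally on the history at that visit, the maximal inequality gives
$$\mathbb E(\log W(x)-b)_+\le(1+a)e^{-b}.$$
The bound (5) is known at the first visit. Hence
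$$\langle S^{-\alpha}(\log Z-L)\rangle\le bI+Ce^{-b}(D+1)/\alpha.$$
Take $b=\log(1/\alpha)$ and use $D\le a\Delta J\le C(I+1)$. This gives
$$\langle S^{-\alpha}(\log Z-L)\rangle\le C\log(1/\alpha)(I+1).\tag{9}$$

Now $-I'(\alpha)=\langle S^{-\alpha}\log S\rangle$ and $\log S=L+\log(S/Z)+(\log Z-L)$. By (7), (8) and (9),
$$-I'(\alpha)\le\big(1/\alpha+C\log(1/\alpha)\big)\big(I(\alpha)+1\big).$$
Integrating from $\alpha$ to $1/2$ gives $I(\alpha)+1\le C(I(1/2)+1)/\alpha$. The comparisons between $I$ and $J$ finish the proof. ∎

## C Proofs and Details of Section 4

### C.1 Proof of Lemma 4.3

Let $\tau_q$ be the time of the $(q+1)$-th discovery with $s(x)\le K$, and take $\tau=\min\{\tau_q,N\}$. Lemmas 3.2 and 3.3 give
$$D(1/2)\le q+K^{-1/4}D(1/4)\le q+CK^{-1/4}(J(1/2)+1),\qquad J(1/2)\le4D(1/2)+C.$$
All these quantities are finite. Choosing $K=K(a,\Delta)$ large, we obtain $J(1/2)\le C(q+1)$ uniformly in $N$.

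Let $N\to\infty$. For $m\ge2$, the expected time spent before step $\tau_q$ at weights at most $e^m$ is at most $eJ(1/m)\le C(q+1)m$. By Markov's inequality and the Borel–Cantelli lemma, at $m=2^j$ this time is eventually at most $2^jj^{3/2}$. Monotonicity gives the claim for all large $m$.

On $\mathcal G$, some $\tau_q$ is infinite, so the bound applies to the whole walk. Finally, all of $[0,t]$ is spent at weights at most $e^{\mu(t)}$. Thus $\mu(t)\to\infty$, and the last assertion follows. ∎

### C.2 Proof of Lemma 4.4

Let $\sigma$ be a stopping time and let $\gamma=(y_0,\dots,y_l)$ be a self-avoiding path from $y_0=X_\sigma$. A step $n\ge\sigma$ has *trace* $\gamma$ if there are times $\sigma\le n_0<\dots<n_l=n$ such that:

- $X_{n_i}=y_i$ for all $i$;
- for $i<l$, we have $X_{n_i+1}=y_{i+1}$, and the walk avoids $y_i$ during $(n_i,n_{i+1}]$.

Every $n\ge\sigma$ has a trace, obtained by taking successive last exits. All its edges were crossed between $\sigma$ and $n$.

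**Lemma C.1.** For each such $\gamma$,
$$\mathbb E\Big[\sum_{n\text{ with trace }\gamma}\frac{\delta_n}{Z_n(X_n)}\ \Big|\ \mathcal F_\sigma\Big]\le\frac C{Z_\sigma(y_0)}.$$

*Proof.* On $\{X_n=y_i\}$, let $Q_i(n)$ be the conditional expectation, given $\mathcal F_n$, of the sum of $\delta_{n_l}/Z_{n_l}(y_l)$ over all admissible continuations of $n_i=n$. We show by downward induction that $Q_i(n)\le\delta_n/Z_n(y_i)$. The case $i=l$ is trivial.

Let $i<l$, and let $\rho$ be the first return to $y_i$ after $n$. By the induction hypothesis and the monotonicity of the weights,
$$Q_i(n)\le\frac1{Z_n(y_{i+1})}\,\mathbb E\Big[\mathbb I[X_{n+1}=y_{i+1}]\sum_{n<r<\rho}\delta_r\,\mathbb I[X_r=y_{i+1}]\ \Big|\ \mathcal F_n\Big].$$
At each $r$ counted in this sum, $\rho=r+1$ has conditional probability $\delta_rZ_n(y_i)$. Given $\mathcal F_{n+1}$, the sum therefore has expectation at most $1/Z_n(y_i)$. The indicator has probability $\delta_nZ_n(y_{i+1})$, which completes the induction.

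Now sum $Q_0$ over the visits to $y_0$. By (2), the total is at most $C\sum_{r\ge0}(Z_\sigma(y_0)+r)^{-2}$. ∎

Let $\sigma_j$ be the first step at which some weight reaches $e^j$, and call $[\sigma_j,\sigma_{j+1})$ *window $j$*. For large $j$, the walk is at that vertex at step $\sigma_j$. In window $j$, take traces from $\sigma_j$ and call a trace *short* if it has at most $\sqrt j$ edges. There are at most $\Delta^{\sqrt j+1}$ short paths from a given vertex.

Call a step *light* if both its endpoints have weight below $e^{j/4}$ when it is taken. Step $n$ is light with conditional probability at most $\Delta e^{j/2}\delta_n/Z_n(X_n)$. By Lemma C.1, among the steps of window $j$ that have a short trace:

- the expected number of light steps is at most $C\Delta^{\sqrt j}e^{-j/2}$;
- the expected time spent at weights at most $e^{j-j^{3/4}}$ is at most $C\Delta^{\sqrt j}e^{-j^{3/4}}$.

Both bounds are summable in $j$. Almost surely, large windows contain no light step with a short trace, and the total lagging time with a short trace is finite.

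It remains to show that, on $\mathcal G$, every step in a large window has a short trace. In window $j$, Lemma 4.3 gives $t\le2j\log^2j$. By Lemma 3.1, a vertex of weight at least $e^{j/4}$ has reward at least $j/5$. By (3), there are at most $10\Delta\log^2j\le\sqrt j/2$ such vertices.

If no light step has yet occurred in the window, every edge of the current trace has such a vertex as an endpoint. The trace is then short, so the next step is not light either. Induction over the steps of the window completes the proof. ∎

### C.3 Proof of Lemma 4.5

Let $\Phi(t)=\sum_xT(t,x)L(t,x)$. Then $\Phi'=2L(t,X(t))$ almost everywhere, and $\Phi\le tM\le t^2$. For large $t$, Lemmas 3.1 and 4.3 give $M\ge t^{0.95}$ and
$$0\le2M-\Phi'\le6t^{3/4}+2t\,\mathbb I[t\text{ is lagging}].\tag{10}$$
By Lemma 4.4, it follows that $\Phi\ge t^{1.9}$ eventually. Therefore
$$\Big(\log\frac\Phi{t^2}\Big)'=\frac{\Phi'-2\Phi/t}\Phi\ge-\frac{2M-\Phi'}{t^{1.9}}.$$
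The right side is integrable at infinity and $\log(\Phi/t^2)\le0$. Thus $\Phi/t^2$ converges to some $h\in(0,1]$.

By (10), $\int_0^tM\sim ht^2/2$. Since $M$ is nondecreasing, $M/t\to h$. Lemma 3.1 gives the same limit for $\mu/t$. ∎

### C.4 Proof of Lemma 4.6

Constants here may also depend on $k$, $h$ and $\eta$. The probabilistic estimate below holds for every fixed integer $k$ and rational $\eta$, so it holds for all of them simultaneously.

If $\mathcal H$ is $\eta$-separated during part of a large window $j$, then $ht=j+o(j)$ there, and Lemma 3.1 gives
$$e^{(1-2\eta)j}\le Z\le e^{j+1}\ \text{ on }U,\qquad Z\le e^{(1-9\eta)j}\ \text{ on the outer boundary }\partial U.\tag{11}$$
Each vertex of $\partial U$ has a neighbor in $U$. During this part of the window it therefore gains time at most
$$e^{(1-9\eta)j}\big/e^{(1-2\eta)j}=e^{-7\eta j}.\tag{12}$$
Summing (12) over windows and applying Lemma 3.1(2) proves the second bound of the lemma.

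For the first bound, fix $x\in U$. Given positive weights $z$ on $U$, let $\psi(z,\cdot)$ solve
$$\sum_{y\in U,\,y\sim u}z_y\big(\psi(z,y)-\psi(z,u)\big)=\frac{z_x}{\sum_{y\in U}z_y}-\mathbb I[u=x]\qquad(u\in U),$$
with $\psi(z,x)=0$. Set $\psi=0$ outside $U$.

After multiplication by $z_u$, this is a Laplace equation with conductances $z_uz_y$ whose right side sums to zero. The Laplacian grounded at $x$ has an inverse of norm at most $C/z_{\min}^2$. Hence $|\psi|\le Cz_{\max}/z_{\min}^2$. Subtracting the equations for two weight vectors shows that increasing one weight by $1$ changes $\psi$ by at most $Cz_{\max}^2/z_{\min}^4$. Under (11), these two bounds are $Ce^{(-1+4\eta)j}$ and $Ce^{(-2+8\eta)j}$.

The increment of $\psi(Z_n,X_n)$ is the sum of
$$\delta_n\,\mathbb I[X_n\in U]\,\big(v_x-\mathbb I[X_n=x]\big)$$
and four errors. We bound each error over any part of window $j$ on which (11) holds. The window contains at most $Ce^j$ steps into $U$.

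1. *Changing weights.* These contribute at most $Ce^{(-1+8\eta)j}$.
2. *Exits from $U$.* For $X_n=u\in U$, the additional drift is $-\delta_n\psi(Z_n,u)\sum_{y\sim u,\,y\notin U}Z_n(y)$. The window lasts at most $Cj$, so the total is at most $Cje^{-5\eta j}$.
3. *Entries into $U$.* For $X_n\in\partial U$, the drift is $\delta_n\sum_{y\in U,\,y\sim X_n}Z_n(y)\psi(Z_n,y)$. By (12), the total is at most $Ce^{-3\eta j}$.
4. *Martingale increments.* These are $\psi(Z_n,X_{n+1})-\mathbb E[\psi(Z_n,X_{n+1})\mid\mathcal F_n]$.

To treat the last error uniformly in $U$, fix at most $k$ indices in $\{1,\dots,j^3\}$ for the list of Section B.1, and one of them for $x$. Sum the increments over those steps of window $j$ at which these vertices are listed, form a connected set, and all have weight at least $e^{(1-2\eta)j}$. This condition is predictable, and the resulting martingale has variance at most $Ce^{(-1+8\eta)j}$.

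By Doob's inequality, it exceeds $e^{-j/4}$ in absolute value with probability at most $Ce^{(-1/2+8\eta)j}$. There are polynomially many choices of indices, so almost surely this happens for none of them when $j$ is large. By (4), these choices cover every relevant $U$.

Now telescope. The endpoint values of $\psi$, and the durations of partial steps in $U$, are at most $Ce^{(-1+4\eta)j}$. The total error in a large window is thus at most $e^{-\eta j}$. Summing over $j\ge\mu(t)-1$ proves the first bound. ∎

### C.5 Proof of Lemma 4.7

All $o(\cdot)$ terms refer to $t_0\to\infty$ and are uniform in $\mathcal H$, in $t_1$, and in times within $[t_0,t_1]$. Time spent outside $\mathcal H$ is lagging, so its total after $t_0$ is $o(1)$.

*Dynamics of one component.* For a component $U$ with adjacency matrix $A_U$, put
$$\ell_U=\log\sum_{x\in U}Z(\cdot,x),\qquad H_U=v^\top A_Uv.$$
By (2) and (11), $(A_Uv)_x\ge c_av_x-o(1)$. Thus $c_a/(2k)\le H_U\le1$.

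Cut an interval $[t,t']$ into pieces in which $\theta_U$ advances by $1$, with a possibly shorter last piece. The $i$-th piece starts no earlier than $t_0+i-1$. By Lemma 4.6 and Gronwall's inequality, the log-weights on this piece stay within $Ce^{-\eta h(t_0+i-1)/2}$ of a solution of the equation in Lemma A.1, run on the clock $\theta_U$.

Any fixed positive power of these errors has sum $o(1)$. Since $\varphi$ is Hölder continuous, we obtain
$$H_U(t')\ge H_U(t)-o(1),\qquad \ell_U(t')-\ell_U(t)=\int_t^{t'}H_U\,d\theta_U+o(1),\tag{13}$$
$$\|v(t')-v(t)\|\le\varphi(H_U(t'))-\varphi(H_U(t))+o(1).\tag{14}$$

*Division of time among components.* Say that $U$ *drops out* at the first time $d\in[t_0,t_1]$ with $\ell_U(d)\le\mu(d)-3\mu(d)^{3/4}$, and put $d=\infty$ if there is none. Before $d$ we have $\ell_U(t)=ht+o(t)$.

After $d$, all time in $U$ is lagging as long as $\ell_U\le\ell_U(d)+1$. By (13) and Lemma 4.4, $\ell_U$ then increases by only $o(1)$. So this condition never fails, and $U$ receives time $o(1)$ after $d$.

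Define $r_U(t)=h/H_U(t)$ for $t<d$, and $r_U(t)=0$ otherwise. This function is bounded and is nonincreasing up to $o(1)$. By (13), for $t<t'$,
$$(t'-t)\,r_U(t')-o(t')\le\theta_U(t')-\theta_U(t)\le(t'-t)\,r_U(t)+o(t').\tag{15}$$

*The shares are nearly constant.* Fix a small $\beta>0$, and put $t_0'=(1+\beta)t_0$ and $t_1'=t_1/(1+\beta)$. If $t_0'\ge t_1'$, then $V=0$ gives an error of at most $3\beta t$. Otherwise, sum (15) over the components, first on $[t_0,t_0']$ and then on $[t_1',t_1]$. This gives
$$\sum_Ur_U(t_0')\le1+o(1),\qquad\sum_Ur_U(t_1')\ge1-o(1).$$
Each $r_U$ therefore varies by $o(1)$ on $[t_0',t_1']$.

Since $r_U\ge h$ before $U$ drops out, no component drops out in $(t_0',t_1']$. For each remaining component, $H_U$ varies by $o(1)$, and by (14) so does $v$.

Set $V_x=r_U(t_0')\,v_x(t_0')$ for $x\in U$, and $V_x=0$ off $\mathcal H$. Lemma 4.6 and (15) give
$$T(t,x)-T(t_0',x)=(t-t_0')V_x+o(t)\qquad(t_0'\le t\le t_1').$$
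The function $T(\cdot,x)$ is $1$-Lipschitz and $\|V\|\le1+o(1)$. The two end intervals thus add an error of at most $4\beta t$. Taking $\beta$ small proves the lemma. ∎

### C.6 Proof of Lemma 4.8

Define the *deficit* of $x$ at time $t$ as $1-L(t,x)/(ht)$. At most $k$ vertices have deficit at most $1/2$. The $k+1$ intervals $(\eta_i/2,20\eta_i)$, for $0\le i\le k$, are disjoint, so one of them contains no deficit.

For this $i$, let $\mathcal H_t$ consist of the vertices with deficit at most $\eta_i/2$. If $\|p(t')-p(t)\|\le\varepsilon_*$, every deficit changes by at most $\Delta\varepsilon_*/h=\eta_k/2$. This proves part 1.

Since $\|p'(t)\|\le1/t$, the set $\mathcal H_t$ is separated throughout $[t,(1+\varepsilon_*)t]$. By Lemma 4.7, applied for the finitely many $\eta_i$, the function $T$ is within $o(t)$ of an affine function on this interval. The intervals starting at $t$ and at $(1+\varepsilon_*/2)t$ overlap in length $\varepsilon_*t/2$, so their slopes differ by $o(1)$.

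For fixed $\Lambda>1$, a bounded number of such intervals covers $[t/\Lambda,2t]$. Hence there is a vector $V$ with $\|V\|\le1+o(1)$ such that, on that range,
$$T(t',\cdot)=T(t/\Lambda,\cdot)+(t'-t/\Lambda)V+o(t).$$
As $\|T(t/\Lambda,\cdot)\|\le t/\Lambda$, we get $\|p(t')-V\|\le2/\Lambda+o(1)$ for $t'\in[t,2t]$. Letting $\Lambda\to\infty$ proves part 2. ∎

### C.7 Proof of Lemma 4.9

Suppose that, for arbitrarily large $t_0$, there is a first time $t_1>t_0$ with $\|p(t_1)-p(t_0)\|=\varepsilon_*$. By Lemma 4.8, $t_1>2t_0$ and $\mathcal H_{t_0}$ is separated throughout $[t_0,t_1]$. Let $V$ be given by Lemma 4.7.

Evaluating at $2t_0$, and using $p(2t_0)=p(t_0)+o(1)$, gives $V=p(t_0)+o(1)$. Evaluating at $t_1$ then gives
$$t_1p(t_1)=t_0p(t_0)+(t_1-t_0)V+o(t_1)=t_1p(t_0)+o(t_1).$$
This contradicts the definition of $t_1$. ∎

### C.8 Proofs of Theorems 4.2 and 4.1

*Proof of Theorem 4.2.* On $\mathcal G$, Lemmas 4.8 and 4.9 provide a finite set $\mathcal H$ that is separated at all large times. By Lemma 3.1, every large time spent outside $\mathcal H$ is lagging. Lemma 4.4 then gives
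$$\sum_n\delta_n\,\mathbb I[X_n\notin\mathcal H]<\infty.$$
Step $n$ makes a discovery with conditional probability at most $a\Delta\delta_n$. Apply the conditional Borel–Cantelli lemma simultaneously to the countably many finite vertex sets. It shows that only finitely many discoveries are made from outside $\mathcal H$. At most $\Delta|\mathcal H|$ discoveries are made from inside $\mathcal H$, so the range is finite. ∎

*Proof of Theorem 4.1.* Apply Lemma 3.2 with $\alpha=1/2$ and $\tau=N$:
$$J(1/2)\le4a\Delta\,J(1/2)+C.$$
Since $4a\Delta<1$, both $J(1/2)$ and $D(1/2)$ are bounded uniformly in $N$. Thus $\mathbb E\sum_xs(x)^{-1/2}<\infty$, where the sum runs over all discovered vertices. Almost surely only finitely many of them have $s(x)\le K$. Hence $\Pr\{\mathcal G\}=1$, and Theorem 4.2 applies. ∎
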